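\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{The density of states of Bernoulli band matrices\\ in dimension two and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For band matrices with random signs on $\Z^d$, $d\geq 2$, we prove that on any bounded
interval of energies the density of states exists once the band width $W$ is large, and is
bounded uniformly in $W$. For $d=1$ we obtain the same bound at scales $\eta\geq e^{-cW}$.
\end{abstract}

\section{Introduction}

Let $|x|$ be the maximum norm on $\Z^d$, and let $W$ be a large integer. Consider the random
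operator on $\ell^2(\Z^d)$ with matrix elements
\begin{equation}
H(x,y)=\begin{cases}\sigma\,\xi_{xy}, & 0<|x-y|\leq W,\\ 0, &\text{otherwise,}\end{cases}
\qquad \sigma=\big((2W+1)^d-1\big)^{-1/2}.
\end{equation}
Here $\xi_{xy}=\xi_{yx}$ are independent real random variables such that
\begin{equation}\label{eq:xi}
\langle\xi_{xy}\rangle=0,\qquad \langle\xi_{xy}^2\rangle=1,\qquad K^{-1}\leq|\xi_{xy}|\leq K,
\end{equation}
and $\langle\cdot\rangle$ stands for expectation. The main example is that of random signs.
In this case the average spectral measure $dN$ is defined by
\[ \int\frac{dN(E)}{E-z}=\big\langle (H-z)^{-1}(0,0)\big\rangle,\qquad \Im z>0 . \]
As $W\to\infty$, it converges weakly to the semicircle law on $[-2,2]$; see \cite{KP}.

The density of states $\rho=N'$ is expected to exist and to be bounded uniformly in $W$.
Sodin \cite{So} stated this problem for $d=1$, together with that of an asymptotic expansion
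of $\rho$, and proved the corresponding results in the bulk for the measure smoothed at scale
$\eta\geq W^{-0.99}$. The obstacle to taking $\eta\to0$ is that the entries are discrete, so
that Wegner's averaging \cite{We} is not available. We prove existence and uniform boundedness
in every dimension $d\geq2$.

\begin{thm*}
For any $d\geq1$ and $K\geq1$ there exists $C=C(d,K)$ such that the following holds for
$W\geq C$. Assume (\ref{eq:xi}). Let $A$ be a non-random real symmetric operator with
$\|A\|\leq K$ and $A(x,y)=0$ for $|x-y|\geq W$, let $B_0\subset\Z^d$ be a cube of side
$\lfloor W/2\rfloor$, and let $|E|\leq K$. Then
\begin{equation}\label{eq:main}
\frac1{|B_0|}\sum_{x\in B_0}\Big\langle\Im\,(H+A-E-i\eta)^{-1}(x,x)\Big\rangle\leq C
\end{equation}
for all $\eta>0$ if $d\geq2$, and for all $\eta\geq e^{-W/C}$ if $d=1$.

In particular, for random signs and $d\geq2$, the measure $dN$ is absolutely continuous on
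$[-K,K]$, and $\rho\leq C/\pi$ there.
\end{thm*}

Since $K$ is arbitrary, the theorem covers the edges $\pm2$ as well as the bulk. Combined with
weak convergence, it implies that for $d\geq2$ the $dN$-measure of every Borel set converges to
its semicircle measure. The operator $A$ can be, for instance, the discrete Laplacian with any
bounded potential.

For Gaussian entries, bounds uniform in $W$ and $\eta$ are known. Disertori, Pinson, and
Spencer \cite{DPS} obtained them, along with precise asymptotics in the bulk, for a special
variance profile in $d=3$; see \cite{DL} for $d=2$ and \cite{ShSh,DLS} for $d=1$. Peled,
Schenker, Shamis, and Sodin \cite{PSSS} proved the upper bound for a wide class of Gaussian band
matrices. For general entries, local semicircle laws \cite{EKYY} reach the scale
$W^{-d+o(1)}$. Much smaller scales appear in the recent work on delocalisation in finite volume,
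for example in \cite{YY,ER} for $d=1$ and in the work of Lai and Yang \cite{LY} on Gaussian
matrices in $d=2$. In these local laws $\eta$ can not be sent to zero at fixed $W$.

For discrete disorder of finite range in $d\geq2$, the general estimate valid at all scales is
the log-H\"older continuity of Craig and Simon \cite{CS}; see Bordenave \cite{Bor} for
weighted graphs. The Wegner-type bounds used to prove localisation for Bernoulli potentials
\cite{DS,LLZ} are far from linear in the length of the interval. Smoothness of the density of
states was shown by Bourgain \cite{Bo} for one-dimensional Bernoulli potentials with certain
small algebraic couplings, and by Chulaevsky \cite{Ch} for single-site potentials of infinite
range.

Our proof is a Peierls argument in the variables dual to the potential, which we call local
times. It shows that, up to an error $e^{-cW^d}$, the local time near $x$ may be cut off at a
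level of order $W^d$. This reduces (\ref{eq:main}) to an estimate at scale $W^{-d}$. No
information on localisation or delocalisation is used. Local times and the Gaussian integral of
Section~\ref{s:window} are familiar from the supersymmetric method \cite{CK,DPS}; the other
borrowed tools are credited where they appear.

\vspace{2mm}\noindent
Section~\ref{s:meth} introduces local times and explains the plan. Section~\ref{s:tech} contains
auxiliary lemmas, and Section~\ref{s:cont} sets up the contour expansion. The two estimates which
make contours small are proved in Sections~\ref{s:window} and~\ref{s:jump}. They are combined in
Section~\ref{s:pf}. Section~\ref{s:rem} discusses the assumptions and what is left open.

\section{Local times, and the plan of the proof}\label{s:meth}

Below, $C,c>0$ depend only on $d$ and $K$, and $W$ is sufficiently large. Replacing $A$ with
$A-E$ and $K$ with $2K$, we take $E=0$. We may assume that $\eta\leq1$. We write $\|\psi\|_X$
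for the $\ell^2$ norm of the restriction of $\psi$ to $X$.

Tile $\Z^d$ by translates of $B_0$, called \emph{blocks}. A block has
$n=\lfloor W/2\rfloor^d$ sites, and $c\leq\sigma^2n\leq1$. The blocks form a copy of $\Z^d$, in
which we also use the maximum norm; two blocks are \emph{neighbours} if they share a face. Any two
sites in the union of two neighbours are at distance less than $W$. Sites at distance at most $W$
(respectively, $2W$) lie in blocks at distance at most $3$ (respectively, $5$).

Let $Q$ be the union of the blocks within distance $5$ of $B_0$. Fix $x_0\in B_0$ and a finite
union of blocks $\Lambda\supset Q$. For a potential $v\in\CC^\Lambda$, extended by zero, set
\[ L(v)=H+A-i\eta-i\one_{\Lambda^c}+v,\qquad F(v)=L(v)^{-1}(x_0,x_0). \]
On the set $\{\Im v\leq0\}$ the function $F$ is holomorphic, $|F|\leq1/\eta$, and $\Im F\geq0$.
With $G_0=(H+A-i\eta)^{-1}$, the resolvent identity gives
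\begin{equation}\label{eq:vol}
|F(0)-G_0(x_0,x_0)|\leq\eta^{-1}\|G_0\delta_{x_0}\|_{\Lambda^c},
\end{equation}
which tends to zero as $\Lambda\uparrow\Z^d$. For any $v\in\CC^\Lambda$, if $\psi\in\ell^2$ solves
$L(v)\psi=a\delta_{x_0}$ with $a\in\{0,1\}$, then
\begin{equation}\label{eq:ward}
a\,\Im\psi(x_0)=\sum_x\big(\eta+\one_{\Lambda^c}(x)-\Im v_x\big)|\psi(x)|^2 .
\end{equation}

A complex symmetric matrix $\Sigma$ is called \emph{dissipative} if $\Im\Sigma\leq0$ as a
quadratic form. If $\Im v\leq0$ and $U$ is finite, the Schur complement of $L(v)$ onto $U$ has the
form $H_U+\Sigma$, where $H_U$ is the restriction of $H$ to $U$, and $\Sigma$ is dissipative and
independent of $H_U$. If $U$ contains all the sites within distance $W$ of $y$, the $y$-th row of
$\Sigma$ is that of $L(v)-H$.

For a finite complex measure $\mu$ on $\{\Im v\leq0\}$, define its \emph{symbol} $m$ and the
quantity $F[m]$ by
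\[ m(t)=\int e^{-iv\cdot t}d\mu(v)\quad(t\in\R_+^\Lambda),\qquad F[m]=\int F(v)\,d\mu(v). \]
Informally, $t_x$ is the time that the particle spends at $x$, and $F[m]$ is the resolvent with
the weight $m(t)$ inserted; $F[1]=F(0)$. By the next lemma, $F[m]$ depends only on $m$.

\begin{lemma}\label{l:uniq}
Let $\mu$ be a finite complex measure on $\Pi=\{u\in\CC^j:\Im u_1,\dots,\Im u_j\leq\kappa\}$ such
that $\int e^{-iu\cdot t}d\mu(u)=0$ for all $t\in\R_+^j$. Then $\int f\,d\mu=0$ for every bounded
continuous $f$ on $\Pi$ which is holomorphic in the interior.
\end{lemma}

\begin{proof}
By translation, let $\kappa=0$. For small $\delta>0$, the Paley--Wiener theorem shows that
$f(u-i\delta\one)\prod_l(1+i\delta u_l)^{-2}$ has the form $\int_{\R_+^j}e^{-iu\cdot t}a(t)dt$
with $a\in L^1$. Its integral against $\mu$ is therefore zero. Let $\delta\to0$.
\end{proof}

Products of symbols correspond to convolutions of measures. We use the following norms, which are
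submultiplicative under convolution:
\[ \|\mu\|_p=\int w(v)^p\,d|\mu|(v),\qquad w(v)=\prod_x(1+|v_x|). \]

The plan is as follows. A symbol which restricts the local time in $Q$ to values below
$T\approx n$ acts like the potential $-i\one_Q/T$, and the corresponding term is bounded. In the
remaining terms, $B_0$ is surrounded by a contour along which the local time crosses the level
$T$. Either many sites of the contour carry a local time of the size of a large constant, or the
local time jumps across the contour. The first possibility is suppressed by oscillation, and the
second one is improbable. Each costs $e^{-cn}$ per block of the contour, whereas the resolvent is
bounded a priori by $e^{CW\log W}$ per block. For $d\geq2$ the gain exceeds the loss.

\section{Cutoff functions, and other auxiliary statements}\label{s:tech}

Set $\hat f(\zeta)=\frac1{2\pi}\int f(s)e^{i\zeta s}ds$. If $f$ is smooth and compactly supported,
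then $f(s)=\int\hat f(\zeta)e^{-i\zeta s}d\zeta$ along any horizontal line.

Let $p\geq2$ be an integer, and let $T\geq2$. Fix a smooth even $\chi_0:\R\to[0,1]$ which equals $1$
on $[-\frac43,\frac43]$ and vanishes outside $[-\frac53,\frac53]$. Following the classical
construction of Ehrenpreis, let $\chi$ be its convolution with $pn$ copies of the uniform
distribution on $[-\frac1{3pn},\frac1{3pn}]$. Then $0\leq\chi\leq1$, $\chi=1$ on $[-1,1]$,
$\chi=0$ outside $[-2,2]$, and
\begin{equation}\label{eq:chihat}
|\hat\chi(\zeta)|\leq\frac{Ce^{2|\Im\zeta|}}{1+|\zeta|^2}\,\min\Big(1,\frac{3pn}{|\zeta|}\Big)^{pn}.
\end{equation}

\begin{lemma}\label{l:chi}
Let $J\subset\Lambda$, $|J|\leq n$, $t_J=\sum_{x\in J}t_x$, and $\Theta=C\exp(3p^2n^2/T)$.
\begin{enumerate}
\item $\chi(t_J/T)$ is the symbol of a measure $\mu$ on $\{u\one_J:\Im u=-1/T\}$ with
$\|\mu\|_p\leq\Theta$.
\item For $\kappa=0$ and for every $\kappa\geq1/T$, $1-\chi(t_J/T)$ is the symbol of a measure
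$\nu_\kappa$ on $\{u\one_J:\Im u=\kappa\}$ with $\|\nu_\kappa\|_p\leq\Theta e^{-\kappa T}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $u=\zeta/T$, and note that
\[ w(u\one_J)^p\min(1,3pn/|\zeta|)^{pn}\leq(1+3pn/T)^{pn}\leq\exp(3p^2n^2/T). \]
Part 1, and part 2 with $\kappa=0$, follow from (\ref{eq:chihat}) on the lines $\Im\zeta=-1$ and
$\Im\zeta=0$. For $\kappa\geq1/T$, invert the Fourier transform of $\chi_+=(1-\chi)\one_{\R_+}$ on
the line $\Im\zeta=\kappa T$, where $\hat\chi_+(\zeta)=i\widehat{\chi_+'}(\zeta)/\zeta$. The
function $\chi_+'$ is the convolution of $-\chi_0'\one_{\R_+}$, which is supported in
$[\frac43,\frac53]$, with the same uniform distributions. Hence on this line $\hat\chi_+$ obeys
(\ref{eq:chihat}) with $e^{-4\kappa T/3}e^{\kappa T/3}=e^{-\kappa T}$ in place of $e^{2|\Im\zeta|}$.
\end{proof}

We also need a cutoff at a single site, with norm close to one.

\begin{lemma}\label{l:g}
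For any $\epsilon>0$ there exist $\gamma\in(0,1)$ and a smooth compactly supported $g$, equal to $1$
on $[-1,1]$, such that for any $p$ and all sufficiently large $\lambda$ the function $g(t_x/\lambda)$
is the symbol of a measure $\mu$ on $\{u\delta_x:\Im u=-\gamma/\lambda\}$ with
$\|\mu\|_p\leq e^\epsilon$.
\end{lemma}

\begin{proof}
Let $g$ be the convolution of $\frac1{2R}\one_{[-R,R]}$, $\one_{[-R-2,R+2]}$, and a smooth
probability density supported in $[-1,1]$. By Cauchy--Schwarz and Plancherel,
$\int_\R|\hat g|\leq(1+2/R)^{1/2}<e^\epsilon$ for large $R$. By dominated convergence,
$\int_{\Im\zeta=-\gamma}|\hat g|<e^\epsilon$ for small $\gamma$, and this remains true with the
weight $(1+|\zeta|/\lambda)^p$ for large $\lambda$.
\end{proof}

In the next two lemmas $X\subset\Z^d$ is finite, and $M=H_X+\Sigma$ with an arbitrary non-random
dissipative $\Sigma$. For $s>0$ and a block $B$, set
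\begin{equation}\label{eq:fB}
G=(M-is)^{-1},\qquad f_B=s\sum_{x\in B\cap X}\Im G(x,x)\in[0,n].
\end{equation}
The first lemma adapts an argument of Erd\H{o}s, Schlein, and Yau \cite{ESY}.

\begin{lemma}\label{l:ball}
If $y\in X$ lies in $B$ or in a neighbour of $B$, and $j\geq4$, then
\[ \PP\Big\{f_B\geq j,\ \Im G(y,y)>\frac{8s}{\sigma^2j}\Big\}\leq2e^{-cj}. \]
\end{lemma}

\begin{proof}
Define $G'$ and $f_B'$ in the same way after deleting $y$ from $X$, and extend $G'$ by zeros. Then
$G-G'$ has rank one and norm at most $2/s$, so $f_B\geq j$ implies $f_B'\geq j/2$. Condition on all
the variables except $\xi=(\xi_{yx})_{x\in B\cap X\setminus\{y\}}$, and suppose that $f'_B\geq j/2$.
Let $R$ be the square root of the restriction of $\Im G'$ to $B\cap X\setminus\{y\}$. Then
$\|R\|^2\leq1/s$ and $\|R\|_{\rm HS}^2\geq j/(2s)$.

By the Schur formula, $-\Im(1/G(y,y))$ is a quadratic polynomial in $\xi$ with leading part
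$\sigma^2\|R\xi\|^2$. It is non-negative for all real $\xi$, hence it is at least
$\sigma^2\|R\xi-b\|^2$ for some vector $b$. It remains to apply the small ball estimate
\cite[Corollary 2.4]{RV}, valid for independent subgaussian coordinates of mean zero and variance one:
\[ \PP\{\|R\xi-b\|<\tfrac12\|R\|_{\rm HS}\}\leq2\exp(-c\|R\|^2_{\rm HS}/\|R\|^2). \qedhere \]
\end{proof}

\begin{lemma}\label{l:few}
Let $0<s\leq1$ and $W\geq W_0(d,K,s)$. If $X$ meets at most $k$ blocks, then with probability at least
$1-e^{-s^2nk/8}$ the matrix $M$ has at most $Csnk$ singular values in $[0,s/2]$.
\end{lemma}

\begin{proof}
If $\|\psi\|=1$ and $\|M\psi\|\leq s/2$, then $\|sG\psi-i\psi\|=\|GM\psi\|\leq1/2$. Since
$\Im G\geq0$, the number of singular values in question is at most $2f$, where $f=\sum_Bf_B$.

Let $j=3s\sqrt n/\sigma$. If $\Im G(y,y)\leq8s/(\sigma^2j)$ for all $y\in B\cap X$, then $f_B<j$.
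By Lemma~\ref{l:ball}, $\PP\{f_B\geq j\}\leq2ne^{-cj}$, whence $\langle f\rangle\leq Csnk$.
Changing one row of the upper triangle of $H_X$ changes $G$ by a matrix of rank at most $2$ and norm
at most $2/s$, and thus changes $f$ by at most $4$. The bounded differences inequality gives
$\PP\{f>\langle f\rangle+snk\}\leq e^{-s^2nk/8}$.
\end{proof}

\section{Contours}\label{s:cont}

Let $q$ be an integer parameter. Split every block of $\Lambda$ into $q$ \emph{cells} of at most
$2n/q$ sites. Set $\chi_B(t)=\prod_J\chi(t_J/T)$, where $J$ runs over the cells of $B$, and
$\chi_B=1$ for the blocks outside $\Lambda$. For fixed $t$ we regard these numbers as probabilities:
colour each block $B$, independently, \emph{small} with probability $\chi_B(t)$, and \emph{large}
otherwise.

Call a block \emph{calm} if all the blocks within distance $5$ of it are small. Let $h(B)=0$ if $B$
is calm, and $h(B)=1$ otherwise; $h$ has finite support. Consider the bonds of the block lattice
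across which $h$ changes, and link two of them if they are sides of a common unit square. A
\emph{contour} $\tau$ consists of a connected component $\Gamma$ of this set of bonds, together with
the colours of all the blocks within distance $6$ of the ends of its bonds. These colours determine
$h$ on every square with a side in $\Gamma$. Therefore $\tau$ occurs with probability
\[ m_\tau(t)=\prod_{B\text{ small in }\tau}\chi_B(t)\prod_{B\text{ large in }\tau}(1-\chi_B(t)). \]

The gradient of $h$, restricted to $\Gamma$, has zero circulation around every unit square. So it is
the gradient of a function $h_\tau$. For $d\geq2$ we normalise $h_\tau$ to vanish outside the smallest
box containing $\Gamma$. For $d=1$, $\Gamma$ is a single bond, and we let $h_\tau$ vanish at
$+\infty$. In both cases $|h_\tau|\leq|\Gamma|$, and $h$ is the sum of $h_\tau$ over the contours
that occur. Evaluating at $B_0$ and averaging over the colours, we obtain an identity between symbols:
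\begin{equation}\label{eq:exp}
1=\chi_Q+\sum_\tau h_\tau(B_0)\,m_\tau,\qquad \chi_Q=\prod_{B\subset Q}\chi_B .
\end{equation}
The sum is finite. From now on we only consider contours with $h_\tau(B_0)\neq0$. For $d\geq2$ such a
contour lies within distance $C|\Gamma|$ of $B_0$, so there are at most $C^\ell$ of them with
$|\Gamma|=\ell$.

Every bond of $\Gamma$ has one end which is not calm. The cube of radius $5$ about this end contains
blocks of both colours, and hence two neighbours of different colours. Selecting greedily, we find
$k\geq c|\Gamma|$ pairs of neighbours
\begin{equation}\label{eq:pairs}
(D_1,B_1),\dots,(D_k,B_k),\qquad \operatorname{dist}(D_i,D_j)\geq10\quad(i\neq j),
\end{equation}
such that $D_i$ is small and $B_i$ is large in $\tau$. The number of blocks coloured by $\tau$ is at
most $Ck$.

Let $\Delta$ be the union of the small blocks of $\tau$. Set $\Xi=Te^{CkW\log W}$ for $d\geq2$, and
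$\Xi=1/\eta$ for $d=1$. The following bound rests on the standard cone argument for lattice
equations (cf.\ \cite{CS,LLZ}).

\begin{lemma}\label{l:cone}
Let $v\in\CC^\Lambda$ and $L(v)\psi=\delta_{x_0}$. If
\begin{equation}\label{eq:flux}
\Im\psi(x_0)\geq\eta\|\psi\|^2+T^{-1}\|\psi\|_\Delta^2,
\end{equation}
then $|\psi(x_0)|\leq1/\eta$ and $|\psi(x_0)|\leq\Xi\,w(v)^2$.
\end{lemma}

\begin{proof}
The first bound is immediate, so let $d\geq2$. Call the sum of the coordinates of a site its level,
and let $e=(W,\dots,W)$. If the level of $x$ is at least that of $x_0$, then $(L(v)\psi)(x+e)=0$. In
this equation the coefficient of $\psi(x)$ has modulus at least $\sigma/K$, and all the other sites
have higher level than $x$. Hence there is $x'$ of higher level such that $|x'-x|\leq2W$ and
\[ |\psi(x)|\leq CW^{2d}\,(1+|v_{x+e}|)\,|\psi(x')| . \]
Start from $x_0$ and repeat this step as long as $x\notin\Delta$.

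If $x\notin\Delta$, no calm end of a bond of $\Gamma$ is within distance $5$ of the block of $x$.
Thus $h_\tau$ takes the same value on the blocks of $x$ and $x'$. The sequence therefore stays in the
support of $h_\tau$, and has to reach $\Delta$ within $CkW$ steps. The sites $x+e$ are distinct, so
$|\psi(x_0)|\leq e^{CkW\log W}w(v)\|\psi\|_\Delta$. Square this and use
$\|\psi\|^2_\Delta\leq T|\psi(x_0)|$.
\end{proof}

Call $v$ \emph{admissible} if $\Im v\leq0$ everywhere and $\Im v\leq-1/T$ on $\Delta\cap\Lambda$.
By (\ref{eq:ward}) and Lemma~\ref{l:cone},
\begin{equation}\label{eq:apriori}
|F(v)|\leq\Xi\,w(v)^2\qquad\text{for admissible }v .
\end{equation}
By Lemma~\ref{l:chi}, $m_\tau$ is the symbol of a measure on admissible potentials.

\section{Local times of moderate size}\label{s:window}

Let $\omega$ be a smooth function supported in $[1,R]$, let $\lambda\geq1$, and let
$S\subset\Lambda$. Denote by $\mu_S$ the measure $\prod_{y\in S}\lambda\hat\omega(\lambda u_y)du_y$ on
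$\R^S$. Its symbol is $\prod_{y\in S}\omega(t_y/\lambda)$.

\begin{prop}\label{p:window}
Suppose that $S$ meets at most $k$ blocks, $\Im v\leq0$, and almost surely $|F(v+u)|\leq F_*$ for all
$u\in\{-i,-2i\}^S$. If $W\geq W_0(d,K,R,\lambda)$, then
\[ \Big|\Big\langle\int F(v+u)\,d\mu_S(u)\Big\rangle\Big|
   \leq F_*\exp\Big(C_\omega\lambda|S|-\frac{\sigma^2\lambda^2|S|^2}{16k}\Big), \]
where $C_\omega$ depends only on $d$, $K$, and $\omega$.
\end{prop}

We shall write $F$ as a polynomial of degree $|S|$ in the variables $\xi$, multiplied by a
superposition of exponentials which are almost orthogonal to all such polynomials.

\begin{proof}
Call a pair $e=\{x,y\}$ of distinct sites of $S$ an edge if they lie in the same block. Let $V$ be the
matrix on $S$ formed by the entries of $H$ on the edges, and condition on all the other entries. The
Schur complement of $L(v)$ onto $S$ is $M+V$, where $M$ is non-random and $\Im M\leq-\eta$. By block
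inversion, $F(v+u)=\alpha_0+\alpha^T(M+V+u)^{-1}\alpha$ with non-random $\alpha_0,\alpha$. By
Cramer's rule,
\begin{equation}\label{eq:cramer}
F(v+u)=\frac{\sum_{I\subset S}P_I\prod_{y\in I}u_y}{\det(M+V+u)},
\end{equation}
where the $P_I$ are polynomials of degree at most $|S|$ in the variables $\xi_e$.

Set $M'=M-i/\lambda$, so that $\|M'^{-1}\|\leq\lambda$. The columns of $V$ have norm at most $K$. For
$u\in\{-i,-2i\}^S$, Hadamard's inequality applied to $1+M'^{-1}(V+u+i/\lambda)$ gives
$|\det(M+V+u)|\leq(C\lambda)^{|S|}|\det M'|$. The numerator in (\ref{eq:cramer}) is affine in each
$u_y$, so interpolation from these points yields
\begin{equation}\label{eq:PI}
|P_I|\leq(C\lambda)^{|S|}\,|\det M'|\,F_* .
\end{equation}

Substitute into (\ref{eq:cramer}) the absolutely convergent integral
\[ \frac1{\det(M+V+u)}=\Big(\frac i\pi\Big)^{|S|}\int_{\CC^S}e^{-i\phi^*(M+V+u)\phi}\,d\phi, \]
integrate over $u$, and average. We obtain
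\[ \Big\langle\int F(v+u)\,d\mu_S(u)\Big\rangle
   =\Big(\frac i\pi\Big)^{|S|}\sum_I\int e^{-i\phi^*M'\phi}\,\Psi_I(\phi)\,\Omega_I(\phi)\,d\phi, \]
where
\[ \Psi_I(\phi)=\big\langle P_I\,e^{-i\phi^*V\phi}\big\rangle,\qquad
   \Omega_I(\phi)=\prod_{y\in S}\omega_y(|\phi_y|^2/\lambda)\,e^{|\phi_y|^2/\lambda}, \]
with $\omega_y=i\omega'/\lambda$ for $y\in I$ and $\omega_y=\omega$ otherwise.

Identify $\CC^S$ with $\R^{2|S|}$. Since $iM'$, and hence its inverse, has positive Hermitian part,
$|\int e^{-i\phi^*M'\phi}e^{-i\zeta\cdot\phi}d\phi|\leq\pi^{|S|}/|\det M'|$ for all real $\zeta$.
By Cauchy--Schwarz with the weight $\prod_j(1+\zeta_j^2)$, the Fourier transform of $\Psi_I\Omega_I$
has $L^1$ norm at most $C^{|S|}\max_\beta\|\partial^\beta(\Psi_I\Omega_I)\|_{L^2}$, where $\beta$ runs
over $\{0,1\}^{2|S|}$. These derivatives of $\Omega_I$ are bounded by $C_\omega^{|S|}$ and supported in
$\mathcal A=\{\phi:\lambda\leq|\phi_y|^2\leq R\lambda\text{ for all }y\}$. Thus
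\begin{equation}\label{eq:toPsi}
\Big|\Big\langle\int F(v+u)\,d\mu_S(u)\Big\rangle\Big|
\leq\frac{(C_\omega\lambda)^{|S|}}{|\det M'|}\,\max_{I,\beta}\,\sup_{\mathcal A}|\partial^\beta\Psi_I| .
\end{equation}

We have $\phi^*V\phi=\sum_e\theta_e\xi_e$, where $\theta_e=2\sigma\,\phi_x\cdot\phi_y$ (the scalar
product in $\R^2$). In particular, $\Psi_I$ is an entire function of the $2|S|$ real coordinates. By
Cauchy's estimate, it suffices to bound it at points $\phi'$ obtained from $\phi\in\mathcal A$ by adding
to each coordinate a complex number of modulus at most one. There $\theta_e$ is replaced with
$\theta_e'=\theta_e+O_\omega(\sigma\sqrt\lambda)$, and $|\theta_e'|\leq C_\omega\sigma\lambda$ is small.

Write $e^{-i\theta_e'\xi_e}=a_e+b_e$, where $a_e$ is the mean. By Taylor's formula,
\[\begin{split}
|a_e|^2+\tfrac12\langle|b_e|^2\rangle
 &=1-\tfrac12(\Re\theta_e')^2+\tfrac32(\Im\theta_e')^2+O(|\theta_e'|^3)\\
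 &\leq\exp\big(-\theta_e^2/8+C_\omega\sigma^2\lambda\big).
\end{split}\]
The terms in the expansion of $\prod_e(a_e+b_e)$ are mutually orthogonal. Those with more than $|S|$
factors $b_e$ do not contribute to $\Psi_I(\phi')$, because $\deg P_I\leq|S|$. The sum of the others has
mean square at most $2^{|S|}\prod_e(|a_e|^2+\frac12\langle|b_e|^2\rangle)$. There are at most
$n|S|\leq|S|/\sigma^2$ edges, hence
\begin{equation}\label{eq:Psi}
|\Psi_I(\phi')|\leq\langle|P_I|^2\rangle^{1/2}\exp\Big(C_\omega\lambda|S|-\frac1{16}\sum_e\theta_e^2\Big).
\end{equation}

Finally, a Gram matrix of vectors in $\R^2$ has rank at most two. For the sites of $S$ in one block
this gives $\sum_{x,y}(\phi_x\cdot\phi_y)^2\geq\frac12(\sum_x|\phi_x|^2)^2$. Removing the diagonal
terms and summing over the blocks, we get
\[ \sum_e\theta_e^2\geq\sigma^2\lambda^2\sum_B|S\cap B|^2-2\sigma^2R^2\lambda^2|S|
   \geq\frac{\sigma^2\lambda^2|S|^2}k-|S| . \]
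Together with (\ref{eq:PI}), (\ref{eq:toPsi}), and (\ref{eq:Psi}), this proves the proposition.
\end{proof}

\section{Absence of jumps}\label{s:jump}

Consider any $k\geq1$ pairs of neighbours as in (\ref{eq:pairs}), and set $D=\bigcup D_i$. Let $U$ be a
union of at most $12^dk$ blocks which includes all the blocks within distance $3$ of the $D_i$. We show
that a solution which is small on $D$ is small on at least half of the blocks $B_i$, whatever the
boundary conditions are. The exponent in the probability has to be proportional to $k$.

\begin{prop}\label{p:jump}
There exist $\theta_0,c_0\in(0,1)$ and $C_0\geq1$, depending only on $d$ and $K$, with the following
property. Let $Z\subset U$ be a non-random set with $|Z|\leq\theta_0nk$. Let $M=H_U+\Sigma$, where
$\Sigma$ is non-random and dissipative, and its rows indexed by $D\setminus Z$ form a matrix of norm at
most $K+3$. Then with probability at least $1-e^{-c_0nk}$ there is a set $I$ of at least $k/2$ indices
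such that
\begin{equation}\label{eq:obs}
\sum_{i\in I}\|\psi\|_{B_i}^2\leq C_0\big(\|\psi\|^2_{D\setminus Z}+\|M\psi\|^2_{U\setminus Z}\big)
\qquad\text{for all }\psi\in\CC^U .
\end{equation}
\end{prop}

By Lemma~\ref{l:few}, the equations outside $D$ have few independent approximate solutions vanishing on
$D$. The equations on $D$ are independent random constraints, which eliminate these solutions. A
similar count of dimensions is used in probabilistic unique continuation \cite{DS,GN}. To make it
quantitative with no loss in $k$, we use the barrier method of Batson, Spielman, and Srivastava
\cite{BSS}, which was applied to random vectors by Srivastava and Vershynin \cite{SV}.

\begin{lemma}\label{l:barrier}
There exists $\delta=\delta(K)\in(0,\frac1{10})$ such that the following holds. Let $r\geq20$, and let
$X,Y$ be finite sets with $r/10\leq|Y|\leq r\leq|X|$. Let $a_y\in\CC^X$, $y\in Y$, be row vectors which
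are affine functions of disjoint collections of the variables $\xi$. Set $S_y=\langle a_y^*a_y\rangle$,
and assume that $\sum_yS_y\leq b_1$. Let $P_0\geq0$ be a non-random matrix with at most $\delta r$
eigenvalues below $b_0$, where $0<b_0\leq b_1$. Then with probability at least $1-e^{-cr}$ there is
$Y'\subset Y$, $|Y'|\leq r/10$, such that
\[ P_0+\sum_{y\in Y}a_y^*a_y\geq\frac{\delta b_0r}{b_1|X|}\sum_{y\in Y\setminus Y'}S_y . \]
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{p:jump}]
Take $\theta_0=\delta/4$. The matrix $H_{U,D_i}$ has $n$ columns, at most $7^dn$ non-zero rows, and
centred entries bounded by $K/\sqrt n$. By Hoeffding's inequality and a net argument, its norm exceeds a
suitable constant $C_1$ with probability at most $e^{-n}$. Call $i$ exceptional if this happens. These
events are independent, so with probability at least $1-2^ke^{-\theta_0nk}$ at most $\theta_0k$ indices
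are exceptional.

Fix a non-random set $\mathcal E$ of at most $\theta_0k$ indices, and put
\[ Z'=Z\cup\bigcup_{i\in\mathcal E}D_i,\qquad Y=D\setminus Z',\qquad X=U\setminus Y . \]
Then $|Z'|\leq\delta nk/2$, and $X$ contains all the $B_i$. Apply Lemma~\ref{l:few} to $M_{X,X}$ with a
small constant $s$. With probability at least $1-e^{-cnk}$, it has at most $\delta nk/2$ singular values
in $[0,s/2]$. In this case $P_0=M_{X\setminus Z',X}^*M_{X\setminus Z',X}$ has at most $\delta nk$
eigenvalues below $b_0=s^2/4$.

Condition on $M_{X,X}$, and apply Lemma~\ref{l:barrier} with $r=nk$ to the rows $a_y=M_{y,X}$. Here
\[ S_y=\Sigma_{y,X}^*\Sigma_{y,X}+\sigma^2\one_{\{x\in X:\,|x-y|\leq W\}}, \]
so we can take $b_1=(K+3)^2+1$, and $S_y\geq\sigma^2\one_{B_i}$ for $y\in D_i\cap Y$. The set
$Y\setminus Y'$ misses at most $nk/4$ sites of $D$. Hence it contains at least $n/2$ sites of $D_i$ for
all $i$ in a set $I$ with $|I|\geq k/2$. Thus, with probability at least $1-2e^{-cnk}$,
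\[\begin{split}
\sum_{i\in I}\|\psi\|^2_{B_i}&\leq C\,\|M(\one_X\psi)\|^2_{U\setminus Z'}\\
&\leq2C\big(\|M\psi\|^2_{U\setminus Z}+\|M_{U,Y}\|^2\,\|\psi\|^2_{D\setminus Z}\big)
\end{split}\]
for all $\psi$. Take a union bound over the at most $2^k$ choices of $\mathcal E$, and then let
$\mathcal E$ be the set of exceptional indices. The matrices $H_{U,D_i}$ occupy disjoint sets of rows, and
$\Sigma$ is symmetric. Therefore $\|M_{U,Y}\|\leq C_1+K+3$, and (\ref{eq:obs}) follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:barrier}]
We may assume that $P_0>0$: add a small multiple of the identity and let it decrease to zero. For $P>0$
and $S\geq0$, let $\mu_j\in(0,\infty]$ be the reciprocals of the eigenvalues of $P^{-1/2}SP^{-1/2}$. They
do not decrease when $P$ increases or $S$ decreases. For $\ell<\min_j\mu_j$, set
\[ \Phi(P,S,\ell)=\tr S(P-\ell S)^{-1}=\sum_j(\mu_j-\ell)^{-1}. \]
Let $\varphi=2b_1|X|/b_0\geq r$. Start with $P=P_0$, $S=\sum_{y\in Y}S_y$, and $\ell=-2\delta r/\varphi$.
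At most $\delta r$ of the $\mu_j$ are below $b_0/b_1$, so
$\Phi\leq\delta r/|\ell|+|X|b_1/b_0=\varphi$.

At each step we choose an unused $y$, reveal $a_y$, add $a_y^*a_y$ to $P$, and subtract $S_y$ from $S$.
This preserves the conditions $\ell<\min_j\mu_j$ and $\Phi\leq\varphi$. We claim that there is
$c_1=c_1(K)\in(0,1)$ such that, for a suitable choice of $y$, with conditional probability at least $c_1$
they still hold after $\ell$ is raised to $\ell'=\ell+c_1/(6\varphi)$.

Indeed, before the step $\mu_j-\ell\geq1/\varphi$, so $\mu_j-\ell'\geq(\mu_j-\ell)/2$. Set
$R=(P-\ell'S)^{-1}$ and $\Pi=\tr SRSR=\sum_j(\mu_j-\ell')^{-2}$. Then
\[ \tr SR\leq2\varphi,\qquad \Phi(P,S,\ell')\leq\varphi+(\ell'-\ell)\Pi . \]
Let $\alpha_y=\tr S_yRSR$ and $\beta_y=\tr S_yR$. Summing over the unused $y$, we have
$\sum\alpha_y=\Pi$ and $\sum(1+\beta_y)\leq3\varphi$. Choose $y$ with
$\alpha_y\geq(1+\beta_y)\Pi/(3\varphi)$.

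The variable $a_yRSRa_y^*$ has conditional mean $\alpha_y$. It is a sum of squares of real affine
functions of the $\xi$, so its second moment is at most $C(K)\alpha_y^2$. By the Paley--Zygmund inequality
it is at least $\alpha_y/2$ with probability at least $2c_1$; this defines $c_1$. By Markov's inequality,
$a_yRa_y^*>\beta_y/c_1$ with probability at most $c_1$. So with probability at least $c_1$
\[ \Phi(P,S,\ell')-\Phi(P+a_y^*a_y,S,\ell')=\frac{a_yRSRa_y^*}{1+a_yRa_y^*}
   \geq\frac{c_1\alpha_y}{2(1+\beta_y)}\geq(\ell'-\ell)\Pi . \]
Subtracting $S_y$ from $S$ does not increase $\Phi$, and the claim follows.

Make $\lfloor r/10\rfloor$ steps, raising $\ell$ whenever possible, and let $Y'$ be the set of used
indices. With probability at least $1-e^{-cr}$, $\ell$ is raised at least $c_1r/40$ times. For
$\delta=c_1^2/960$, its final value is then at least $2\delta r/\varphi$. The inequality $P\geq\ell S$
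gives the assertion.
\end{proof}

\section{Proof of Theorem}\label{s:pf}

We choose the parameters in the following order; all of them depend only on $d$ and $K$. Take
$\theta_0,c_0,C_0$ from Proposition~\ref{p:jump}, and set $\epsilon=c_0/10$. Take integers
$q\geq8/\theta_0$ and $p$ with $2^{(p-2)\theta_0/4}\geq e$. Take $\theta\in(0,\theta_0/4]$ such that
\begin{equation}\label{eq:theta}
\sum_{j\leq\theta r}\binom rj3^j\leq e^{\epsilon r}\qquad(r\geq1).
\end{equation}
Take $g$ and $\gamma$ from Lemma~\ref{l:g}, and set
\[ R_0=\frac{8qC_0}{\gamma\theta},\qquad \omega(s)=(1-g(s))\,g(s/R_0)\,\one_{\{s>0\}} . \]
Last, let $\lambda\geq2$ be a large constant. For $W$ large in terms of all these, put
\[ T=\frac{2C_0\lambda n}\gamma,\qquad \kappa=\frac\gamma{C_0\lambda},\qquad\text{so that }\ \kappa T=2n . \]

\begin{lemma}\label{l:contour}
For every contour, $|\langle F[m_\tau]\rangle|\leq\Xi\,e^{-c_0nk/2}$.
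\end{lemma}

\begin{proof}
Let $D=\bigcup D_i$, with the pairs (\ref{eq:pairs}). Multiply $m_\tau$ by
\begin{equation}\label{eq:split}
1=\sum_{Z_1\subset D\cap\Lambda}\ \prod_{y\in Z_1}\big(1-g(t_y/\lambda)\big)
  \prod_{y\in(D\cap\Lambda)\setminus Z_1}g(t_y/\lambda),
\end{equation}
and write $m_\tau=m'+m''$, where $m'$ collects the terms with $|Z_1|>\theta nk$.

We represent every factor $\chi(t_J/T)$ as in part 1 of Lemma~\ref{l:chi}, and every factor $g$ as in
Lemma~\ref{l:g}. Then $\chi_B$ and $1-\chi_B$ have norm at most $(2\Theta)^q$, and $1-g$ has norm at most
$3$. Since $\Theta\leq C\exp(3p^2n/\lambda)$, for large $\lambda$ and $W$ we have
\begin{equation}\label{eq:cheap}
q^k\,\Theta^k\,(2\Theta)^{q\cdot\#\{\text{blocks of }\tau\}}\leq e^{\epsilon nk}.
\end{equation}

\emph{The symbol $m'$.} For each $y\in Z_1$ substitute
\[ 1-g(s)=\omega(s)+(1-g(s))(1-g(s/R_0)),\qquad s=t_y/\lambda\geq0, \]
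and expand. The second summand vanishes for $t_y\leq R_0\lambda$. On the other hand, $m_\tau$ vanishes
unless $\sum_{y\in D\cap\Lambda}t_y\leq2qTk=R_0\lambda\cdot\theta nk/2$. So the terms in which the second
summand is chosen more than $\theta nk/2$ times are identically zero.

At most $3^{nk}$ terms remain. Each of them is the product of $\prod_{y\in S}\omega(t_y/\lambda)$, where
$S\subset D$ and $|S|\geq\theta nk/2$, and of the symbol of a measure on admissible potentials $v$ with
norm at most $C^{nk}$. By (\ref{eq:apriori}), Proposition~\ref{p:window} applies to every such $v$ with
$F_*=9^{nk}\,\Xi\,w(v)^2$. As $\omega$ does not depend on $\lambda$, for large $\lambda$ we obtain
\begin{equation}\label{eq:m1}
|\langle F[m']\rangle|\leq\Xi\exp\big((C_\omega\lambda-c\theta^2\lambda^2)\,nk\big)\leq\Xi\,e^{-nk}.
\end{equation}

\emph{The symbol $m''$.} Order the cells of each $B_i$, and expand
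\[ 1-\chi_{B_i}=\sum_J\big(1-\chi(t_J/T)\big)\prod_{J'<J}\chi(t_{J'}/T). \]
A term of $m''$ is now specified by $Z_1$ and by cells $J_i\subset B_i$, $i=1,\dots,k$. Its contribution to
$\langle F[m'']\rangle$ is $\int\mathcal I(v)\,d\mu(v)$, where
\[ \mathcal I(v)=\Big\langle\int F\Big(v+\sum_iu_i\one_{J_i}\Big)\prod_id\nu_0(u_i)\Big\rangle \]
and $\mu$ represents all the factors other than the $1-\chi(t_{J_i}/T)$. Every $v$ in the support of $\mu$
is admissible, and satisfies
\begin{equation}\label{eq:extra}
\one_{\Lambda^c}(y)-\Im v_y\geq1/T+\gamma/\lambda\qquad(y\in D\setminus Z_1).
\end{equation}
We claim that for such $v$
\begin{equation}\label{eq:Iv}
|\mathcal I(v)|\leq2e^{-c_0nk}\,\Xi\,\Theta^k\,w(v)^p .
\end{equation}
By (\ref{eq:apriori}), the integral inside the average is always bounded by $\Xi\,\Theta^kw(v)^2$. If
$|v_y|>1$ at more than $\theta_0nk/4$ sites, then $w(v)^2\leq e^{-nk}w(v)^p$, and (\ref{eq:Iv}) holds.
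Otherwise the set
\[ Z=Z_1\cup\{y\in D:|v_y|>1\}\cup J_1\cup\dots\cup J_k\cup\{x_0\} \]
has at most $\theta_0nk$ elements. Let $U$ consist of $B_0$ and the blocks within distance $3$ of the
$D_i$, and let $M$ be the Schur complement of $L(v)$ onto $U$. Apply Proposition~\ref{p:jump},
conditionally on the entries outside $H_U$. The event on which its conclusion fails contributes at most
$e^{-c_0nk}\,\Xi\,\Theta^kw(v)^2$ to $\mathcal I(v)$.

Now fix a realisation for which (\ref{eq:obs}) holds. Let $u=\sum u_i\one_{J_i}$, where
$\Im u_i\leq\kappa$ for $i\in I$, and $u_i\in\R$ for $i\notin I$. Suppose that $\psi\in\ell^2$ and
$L(v+u)\psi=a\delta_{x_0}$, $a\in\{0,1\}$. Then $L(v)\psi$ is supported in $Z$, so $M(\psi|_U)$ vanishes on
$U\setminus Z$, and (\ref{eq:obs}) gives
\[ \kappa\sum_{i\in I}\|\psi\|_{J_i}^2\leq\frac\gamma\lambda\,\|\psi\|^2_{D\setminus Z}. \]
By (\ref{eq:ward}) and (\ref{eq:extra}),
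$a\,\Im\psi(x_0)\geq\eta\|\psi\|^2+T^{-1}\|\psi\|_\Delta^2$. The case $a=0$ shows that $L(v+u)$ is
injective. Being a finite rank perturbation of an invertible operator, it is invertible. The case $a=1$
gives (\ref{eq:flux}).

Hence $F(v+u)$ is holomorphic and bounded for $\Im u_i\leq\kappa$, $i\in I$, and
$|F(v+u)|\leq\Xi\,w(v)^2w(u)^2$ there. By Lemma~\ref{l:uniq} we may replace $\nu_0$ with $\nu_\kappa$ for
all $i\in I$. By Lemma~\ref{l:chi}, this improves the bound $\Xi\,\Theta^kw(v)^2$ by the factor
$e^{-\kappa T|I|}\leq e^{-nk}$, and (\ref{eq:Iv}) is proved.

Integrate (\ref{eq:Iv}) and sum over the terms. By (\ref{eq:theta}), the factors coming from
(\ref{eq:split}) contribute at most $e^{2\epsilon nk}$ in total, and the others are controlled by
(\ref{eq:cheap}). Thus $|\langle F[m'']\rangle|\leq2\,\Xi\,e^{(3\epsilon-c_0)nk}$. Together with
(\ref{eq:m1}), this proves the lemma.
\end{proof}

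It remains to bound the first term of (\ref{eq:exp}). This is the only place where we average over $x_0$.

\begin{lemma}\label{l:calm}
$\displaystyle\frac1n\sum_{x_0\in B_0}\big|\langle\Im F[\chi_Q]\rangle\big|\leq C$.
\end{lemma}

\begin{proof}
Represent each of the $11^dq$ factors of $\chi_Q$ by the real measure $T\hat\chi(Tu)du$ on $\R$. By
(\ref{eq:chihat}), it is dominated by a constant multiple of the Cauchy distribution of width $1/T$. Since
$\Im F\geq0$, Poisson's formula gives
\[ |\Im F[\chi_Q]|\leq C\,\Im F(-i\one_Q/T). \]
Let $s=\eta+1/T\in[c/n,2]$, and let $D$ be a neighbour of $B_0$. The Schur complement of $L(-i\one_Q/T)$
onto $Q$ is $H_Q+\Sigma-is$, where $\Sigma$ is dissipative and its rows indexed by $D$ are those of $A$.
Condition on $\Sigma$. In the notation (\ref{eq:fB}), with $X=Q$ and $f=f_{B_0}$, it suffices to prove that
\begin{equation}\label{eq:micro}
\langle f\rangle\leq C(1+ns).
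\end{equation}
We may assume that $\Sigma$ is real. Indeed, by Poisson's formula the resolvent $G$ is the Cauchy average
over $\zeta\in\R$ of the resolvents corresponding to $\Re\Sigma-\zeta\,\Im\Sigma$, and these matrices have
the same rows indexed by $D$. For real $\Sigma$ we have $\Im G=sGG^*$.

Apply Proposition~\ref{p:jump} to $H_Q+\Sigma-is$ and the single pair $(D,B_0)$. By (\ref{eq:theta}), with
probability at least $1-e^{-c_0n/2}$ the inequality (\ref{eq:obs}) holds for all $Z\subset D$ with
$|Z|\leq\theta n$. Summing it over the columns $\psi$ of $G$ and multiplying by $s^2$, we get
\begin{equation}\label{eq:self}
f\leq C_0\Big(s\sum_{y\in D\setminus Z}\Im G(y,y)+s^2|Q|\Big).
\end{equation}
Let $j\geq C(1+ns)$ with a large $C$, and take $Z=\{y\in D:\Im G(y,y)>8s/(\sigma^2j)\}$. For this set the
right-hand side of (\ref{eq:self}) is less than $j$. By Lemma~\ref{l:ball} and Markov's inequality,
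\[ \PP\{f\geq j\}\leq e^{-c_0n/2}+\PP\{f\geq j,\ |Z|>\theta n\}\leq e^{-c_0n/2}+2\theta^{-1}e^{-cj}. \]
Since $f\leq n$, this implies (\ref{eq:micro}).
\end{proof}

Let $d\geq2$. Then $n\geq cW^2$, so $\Xi\leq e^{c_0nk/4}$ for large $W$. Recall that $k\geq c|\Gamma|$. By
(\ref{eq:exp}) and Lemma~\ref{l:contour},
\begin{equation}\label{eq:final}
\big|\langle F(0)\rangle-\langle F[\chi_Q]\rangle\big|\leq\sum_{\ell\geq1}\ell\,C^\ell e^{-cn\ell}\leq e^{-cn/2},
\end{equation}
uniformly in $\eta$ and $\Lambda$. Apply Lemma~\ref{l:calm}, and let $\Lambda\uparrow\Z^d$ using
(\ref{eq:vol}). This gives (\ref{eq:main}). For random signs and $A=0$ all the terms in (\ref{eq:main}) are
equal, so the Poisson integral of $dN$ is at most $C/\pi$ for all $|E|\leq K$ and $\eta>0$. The statement
about $\rho$ follows by letting $\eta\to0$.

Let $d=1$, and let $\mathsf x$ be the operator of multiplication by $x-x_0$. Then
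\[ \|\mathsf xG_0\delta_{x_0}\|=\|G_0[H+A,\mathsf x]G_0\delta_{x_0}\|\leq CW^2\eta^{-2}. \]
So the right-hand side of (\ref{eq:vol}) is at most $1$ for an interval $\Lambda$ of at most
$CW^2\eta^{-3}$ sites. There are then at most $CW^2\eta^{-3}$ contours, and by Lemma~\ref{l:contour} the
left-hand side of (\ref{eq:final}) is at most $CW^2\eta^{-4}e^{-c_0n/2}$. This is less than $1$ for
$\eta\geq e^{-cW}$, and (\ref{eq:main}) again follows from Lemma~\ref{l:calm}. \qed

\section{Concluding remarks}\label{s:rem}

{\bf i.} The lower bound on $|\xi_{xy}|$ was used only in Lemma~\ref{l:cone}. Some such condition is
necessary: if the entries can vanish, isolated sites produce an atom of $dN$ at zero. The shape of the band
matters too. In a block band matrix with sign entries, two sites $x,y$ of one block have the same couplings
to all the other sites with positive probability. Then $\delta_x-\delta_y$ is an eigenvector, and $dN$ again
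has atoms.

\vspace{1mm}\noindent
{\bf ii.} Three parts of the problem in \cite{So} are not settled here. First, for $d=1$ a contour does not
become longer as it moves away from $B_0$, and for this reason the argument stops at $\eta=e^{-cW}$. Second,
the constant $C_0$ grows with the energy, so for a fixed $W$ we do not cover the far tails of the spectrum,
which extend to $|E|\approx W^{d/2}$. Third, we prove neither pointwise convergence of $\rho$ nor an
asymptotic expansion. For $d\geq2$, (\ref{eq:final}) reduces these last questions, up to an exponentially
small error, to the study of $\langle F[\chi_Q]\rangle$.

\begin{thebibliography}{99}

\bibitem{BSS} J.~Batson, D.~A.~Spielman, N.~Srivastava,
Twice-Ramanujan sparsifiers, SIAM J.\ Comput.\ 41 (2012), 1704--1721.

\bibitem{Bor} C.~Bordenave,
Logarithmic regularity of spectral measures on infinite graphs, arXiv:2606.03006.

\bibitem{Bo} J.~Bourgain,
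An application of group expansion to the Anderson--Bernoulli model,
Geom.\ Funct.\ Anal.\ 24 (2014), 49--62.

\bibitem{CK} M.~Campanino, A.~Klein,
A supersymmetric transfer matrix and differentiability of the density of states in the
one-dimensional Anderson model, Commun.\ Math.\ Phys.\ 104 (1986), 227--241.

\bibitem{Ch} V.~Chulaevsky,
Universality of smoothness of density of states in arbitrary higher-dimensional disorder under
non-local interactions I, arXiv:1604.08534.

\bibitem{CS} W.~Craig, B.~Simon,
Log H\"older continuity of the integrated density of states for stochastic Jacobi matrices,
Commun.\ Math.\ Phys.\ 90 (1983), 207--218.

\bibitem{DS} J.~Ding, C.~K.~Smart,
Localization near the edge for the Anderson Bernoulli model on the two dimensional lattice,
Invent.\ Math.\ 219 (2020), 467--506.

\bibitem{DL} M.~Disertori, M.~Lager,
Density of states for random band matrices in two dimensions, arXiv:1606.09387.

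\bibitem{DLS} M.~Disertori, M.~Lohmann, S.~Sodin,
The density of states of 1D random band matrices via a supersymmetric transfer operator,
arXiv:1810.13150.

\bibitem{DPS} M.~Disertori, H.~Pinson, T.~Spencer,
Density of states for random band matrices, Commun.\ Math.\ Phys.\ 232 (2002), 83--124.

\bibitem{EKYY} L.~Erd\H{o}s, A.~Knowles, H.-T.~Yau, J.~Yin,
The local semicircle law for a general class of random matrices,
Electron.\ J.\ Probab.\ 18 (2013), no.~59.

\bibitem{ER} L.~Erd\H{o}s, V.~Riabov,
The zigzag strategy for random band matrices, arXiv:2506.06441.

\bibitem{ESY} L.~Erd\H{o}s, B.~Schlein, H.-T.~Yau,
Wegner estimate and level repulsion for Wigner random matrices,
Int.\ Math.\ Res.\ Not.\ (2010), 436--479.

\bibitem{GN} S.~Ganguly, A.~Nachmias,
Eigenfunctions of Bernoulli Schr\"odinger operators have almost full support, arXiv:2612.35493.

\bibitem{KP} A.~M.~Khorunzhy, L.~A.~Pastur,
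Limits of infinite interaction radius, dimensionality and the number of components for random
operators with off-diagonal randomness, Commun.\ Math.\ Phys.\ 153 (1993), 605--646.

\bibitem{LY} X.~Lai, F.~Yang,
Localization lengths for two-dimensional random band matrices: exponential lower bounds,
arXiv:2609.24426.

\bibitem{LLZ} L.~Li, S.~Liu, L.~Zhang,
Localization near the edge for the lattice Anderson--Bernoulli model on general dimension,
arXiv:2609.30209.

\bibitem{PSSS} R.~Peled, J.~Schenker, M.~Shamis, S.~Sodin,
On the Wegner orbital model, arXiv:1608.02922.

\bibitem{RV} M.~Rudelson, R.~Vershynin,
Hanson--Wright inequality and sub-gaussian concentration,
Electron.\ Commun.\ Probab.\ 18 (2013), no.~82.

\bibitem{ShSh} M.~Shcherbina, T.~Shcherbina,
Transfer matrix approach to 1d random band matrices: density of states, arXiv:1603.08476.

\bibitem{So} S.~Sodin,
An estimate for the average spectral measure of random band matrices,
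J.\ Stat.\ Phys.\ 144 (2011), 46--59, arXiv:1101.4413.

\bibitem{SV} N.~Srivastava, R.~Vershynin,
Covariance estimation for distributions with $2+\varepsilon$ moments,
Ann.\ Probab.\ 41 (2013), 3081--3111.

\bibitem{We} F.~Wegner,
Bounds on the density of states in disordered systems, Z.\ Phys.\ B 44 (1981), 9--15.

\bibitem{YY} H.-T.~Yau, J.~Yin,
Delocalization of one-dimensional random band matrices, arXiv:2501.01718.

\end{thebibliography}
\end{document}
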